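\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\vv}{\mathsf{v}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Gnp}{G^{(k)}_{n,p}}
\setlist[enumerate]{label=(\alph*)}

\title{Irrational and undecidable Ramsey thresholds in random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The R\"odl--Ruci\'nski theorem and the recently proved Kohayakawa--Kreuter conjecture place the Ramsey thresholds of random graphs at explicit rational powers of $n$. We show that no such theorem exists for hypergraphs. Fix a number of colors $r\ge2$ and any sufficiently large uniformity $k$. For every polynomial-time computable real number $\xi$, such as $\sqrt2$ or $\pi$, we construct a single $k$-uniform hypergraph whose $r$-color Ramsey threshold is $n^{-\alpha+o(1)}$ with $\alpha-\xi\in\mathbb Q$. We also prove that no algorithm determines the exponent $\alpha$ of a given $k$-uniform hypergraph, even under the promise that it is rational. The same conclusions hold for the best constant in the deterministic decomposition problem underlying the Kohayakawa--Kreuter conjecture.

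MSC classifications: 05D10, 05C80 (primary), 05C65, 03D35 (secondary).
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns two ways of measuring how sparse a Ramsey hypergraph can be. The probabilistic way asks for the density at which a random hypergraph becomes Ramsey. The deterministic way asks for the weakest bound on edge-to-vertex ratios which guarantees that a hypergraph can be decomposed into parts avoiding prescribed subgraphs.

For graphs, the probabilistic question is answered by a short formula. The last step in proving this formula was to show that bounded-size Ramsey graphs are too dense to interfere with it. For hypergraphs they can interfere. We show that they can even be made to carry out arbitrary computations, and that the location of the threshold then records the outcome.

\subsection{Ramsey properties of random hypergraphs}
A \emph{$k$-graph} is a $k$-uniform hypergraph. We write $\vv(G)$ and $\e(G)$ for the numbers of vertices and edges of $G$, and subgraphs are taken without isolated vertices. We call $G$ \emph{Ramsey} for $(H_1,\dots,H_r)$ if, however its edges are colored with $1,\dots,r$, some color $i$ contains a copy of $H_i$. If $H_1=\dots=H_r=F$, we call $G$ \emph{$r$-Ramsey} for $F$.

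Let $\Gnp$ be the binomial random $k$-graph. The tuple $(H_1,\dots,H_r)$ has \emph{threshold exponent} $\alpha$ if, for every $\varepsilon>0$,
\[
\lim_{n\to\infty}\Pr\big(\Gnp\text{ is Ramsey for }(H_1,\dots,H_r)\big)=
\begin{cases}1&\text{if }p\ge n^{-\alpha+\varepsilon},\\0&\text{if }p\le n^{-\alpha-\varepsilon}.\end{cases}
\]
We denote the threshold exponent of the $r$-tuple $(F,\dots,F)$ by $\alpha_r(F)$, when it exists. Three densities appear in the known results:
\[
m(G)=\max_{\emptyset\ne J\subseteq G}\frac{\e(J)}{\vv(J)},\qquad
m_k(H)=\max_{J\subseteq H,\ \e(J)\ge2}\frac{\e(J)-1}{\vv(J)-k},
\]
\[
m_k(H_1,H_2)=\max_{\emptyset\ne J\subseteq H_1}\frac{\e(J)}{\vv(J)-k+1/m_k(H_2)}.
\]
R\"odl and Ruci\'nski \cite{RR95} proved that $\alpha_r(F)=1/m_2(F)$ for every graph $F$ containing a cycle. Kohayakawa and Kreuter \cite{KK} conjectured an asymmetric extension, which is now a theorem. We state only what it says about the exponent.

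\begin{theorem}\label{thm:KK}
If $H_1,\dots,H_r$ are graphs with $m_2(H_1)\ge\dots\ge m_2(H_r)$ and $m_2(H_2)>1$, then $(H_1,\dots,H_r)$ has threshold exponent $1/m_2(H_1,H_2)$.
\end{theorem}

The $1$-statement is due to Mousset, Nenadov and Samotij \cite{MNS}, and the case $m_2(H_1)=m_2(H_2)$ to Kuperwasser and Samotij \cite{KS}. Bowtell, Hancock and Hyde \cite{BHH} and Kuperwasser, Samotij and Wigderson \cite{KSW} reduced the rest to a deterministic statement: every graph $G$ that is Ramsey for $(H_1,H_2)$ has $m(G)>m_2(H_1,H_2)$. This statement was proved by Christoph, Martinsson, Steiner and Wigderson \cite{CMSW}, who pointed to two remaining problems. One, the extension to families of graphs, has since been settled by Yancey \cite{Y}. The other is the extension to hypergraphs.

The hypergraph problem goes back to R\"odl and Ruci\'nski \cite{RR98}. The $1$-statement at $n^{-1/m_k(F)}$ was proved by Conlon and Gowers \cite{CG} and by Friedgut, R\"odl and Schacht \cite{FRS}. Matching $0$-statements are known for cliques \cite{NPSS} and for many other hypergraphs and tuples \cite{BHH}. There are also two known kinds of exception. For star-like hypergraphs, the threshold is that of the appearance of a fixed Ramsey subgraph. For $k\ge4$, Gugelmann, Nenadov, Person, \v Skori\'c, Steger and Thomas \cite{GNPSST} found disjoint unions $F=F_1\sqcup F_2$ with $\alpha_2(F)=1/m_k(F_1,F_2)$. In all these cases the exponent is a rational number given by a finite optimization, and one might hope to complete the list. In a recent survey, Conlon \cite{C} suggested that a determination in full generality might be ``very difficult, or even impossible''.

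\subsection{Our results}
We prove that it is impossible. A real number is \emph{polynomial-time computable} if it can be approximated to within $2^{-n}$ in time polynomial in $n$. All real algebraic numbers have this property, as do $e$ and $\pi$; see \cite{Ko}.

\begin{theorem}\label{thm:irr}
For every $r\ge2$ there is $k_0(r)$ such that the following holds for all $k\ge k_0(r)$. For every polynomial-time computable real $\xi$, there is a $k$-graph $F$ such that $\alpha_r(F)$ exists and $\alpha_r(F)-\xi$ is rational.
\end{theorem}

Thus, with two colors and in one fixed uniformity, the threshold exponents include algebraic numbers of every degree as well as transcendental numbers. Nor can the rational exponents be described effectively.

\begin{theorem}\label{thm:undec}
Fix $r\ge2$ and $k\ge k_0(r)$.
\begin{enumerate}
\item No algorithm decides, given a $k$-graph $F$ and a rational $q$, whether $\alpha_r(F)=q$. This holds even under the promise that $\alpha_r(F)$ exists and is rational.
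\item No algorithm decides, given a $k$-graph $F$ for which $\alpha_r(F)$ exists, whether $\alpha_r(F)$ is rational.
\end{enumerate}
\end{theorem}

Both theorems have a deterministic origin. Following Kurek and Ruci\'nski \cite{KR}, consider the \emph{Ramsey density}
\[
m_{\inf}(H_1,H_2)=\inf\{m(G):G\text{ is Ramsey for }(H_1,H_2)\}.
\]
This is the largest $m$ such that every $G$ with $m(G)<m$ decomposes into an $H_1$-free part and an $H_2$-free part. The main theorem of \cite{CMSW} bounds it from below for graphs.

\begin{theorem}\label{thm:det}
For $k\ge k_0(2)$, Theorems \ref{thm:irr} and \ref{thm:undec} remain true with $F$ replaced by a pair $(H_1,H_2)$ of connected $k$-graphs, and $\alpha_r(F)$ replaced by $1/m_{\inf}(H_1,H_2)$. For the pairs we construct, this number is also the threshold exponent of $(H_1,H_2)$.
\end{theorem}

When the exponent is irrational, the infimum is not attained. The threshold is then set by an infinite sequence of ever sparser Ramsey hypergraphs, which is a different mechanism from those listed above.

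We mention three limits of these results. Our $k_0(r)$ is enormous, so we say nothing about small uniformities. Like the examples in \cite{GNPSST}, our $F$ has two components. Finally, the exponents that we construct can be approximated to any precision; Theorem \ref{thm:undec} concerns their exact values.

Undecidability has appeared in extremal combinatorics in the work of Hatami and Norin \cite{HN} on homomorphism densities, and in recent work on Tur\'an densities of finite families of hypergraphs (see Li and Liu \cite{LL}). Questions of rationality and computability have also been raised for the exponents of graph bootstrap percolation \cite{KMNPPZ}. The idea that sparse random structures can encode computation, and the bookkeeping by $\vv-\alpha\e$ that we use, go back to Shelah and Spencer \cite{SS}. They work with arbitrary first-order sentences, whereas we have only one forbidden monochromatic hypergraph at our disposal.

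Section \ref{sec:overview} derives our results from two independent statements, Theorems \ref{thm:sim} and \ref{thm:prog}, and outlines their proofs. Section \ref{sec:setup} constructs the hypergraphs, and Section \ref{sec:sim} proves Theorem \ref{thm:sim}. Theorem \ref{thm:prog} is proved in Sections \ref{sec:clock} and \ref{sec:prog}. Section \ref{sec:conc} contains open problems.

\section{Proof overview}\label{sec:overview}
\subsection{Proof of the main results assuming Theorems \ref{thm:sim} and \ref{thm:prog}}
We pass from computations to hypergraphs through weighted systems of Horn clauses.

\begin{definition}
Fix an integer $a\ge1$. A \emph{tuple} is a sequence of $a$ distinct objects. A \emph{rule} $R$ consists of a rational \emph{cost} $c(R)$ and a nonempty list of tuples of variables, namely at most three \emph{premises} and at most one \emph{conclusion}. We write $V(R)$ for the set of variables in these tuples. A \emph{program} is a finite set of rules.

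A \emph{cell} is a rule $R$ of the program together with an injection of $V(R)$ into a set of \emph{points}. It inherits a cost, premises and a conclusion from $R$. A \emph{system} is a finite set of cells. Its \emph{derivable} tuples form the smallest set that contains the conclusion of a cell whenever it contains all premises of that cell. The system is \emph{contradictory} if some cell has no conclusion and has all its premises derivable.
\end{definition}

For a system $\cS$, let $V(\cS)$ be the set of points in its tuples, and let $Z(\cS)$ be the set of first entries of its tuples. We call $\cS$ \emph{tidy} if the points of $Z(\cS)$ occur only as first entries. Given $x,\theta\in(0,1)$, the \emph{potential} of $\cS$ is
\[
\Delta(\cS)=|V(\cS)|-\theta|Z(\cS)|+\sum_{\gamma\in\cS}\big(x-c(\gamma)\big).
\]

\begin{definition}
The pair $(x,\theta)$ is \emph{supercritical} for a program if there is a tidy contradictory system all of whose nonempty subsystems have positive potential. It is \emph{subcritical} if there is $T$ such that every contradictory system has a subsystem of at most $T$ cells with negative potential.
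\end{definition}

Our first ingredient turns any program into a Ramsey problem.

\begin{theorem}\label{thm:sim}
For every program $\Pi$ and every $r\ge2$ there are $k_0$ and a rational $\mu>0$ such that, for every $k\ge k_0$, there is an integer $\alpha_0$ with the following property. From an integer $\ell\ge2$ one can compute connected $k$-graphs $S$ and $Q$ such that, whenever
\[
0<x<1/\ell,\qquad \theta=1-\ell x,\qquad \alpha=\alpha_0-\mu x,\qquad p=n^{-\alpha},
\]
the following hold for the $r$-tuple $(S,\dots,S,Q)$.
\begin{enumerate}
\item If $(x,\theta)$ is subcritical, then no $G$ with $m(G)\le1/\alpha$ is Ramsey for $(S,\dots,S,Q)$, and a.a.s.\footnote{That is, with probability tending to $1$ as $n\to\infty$.} neither is $\Gnp$.
\item If $(x,\theta)$ is supercritical, then some $G$ with $m(G)<1/\alpha$ is Ramsey for $(S,\dots,S,Q)$. Moreover, $\Gnp$ is a.a.s.\ $r$-Ramsey for $S\sqcup Q$.
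\end{enumerate}
\end{theorem}

The second ingredient is one program whose critical point can be steered by $\ell$ alone. An \emph{efficient expansion} of a real $\xi$ is an algorithm, supplied with a polynomial bound on its running time, that maps $n$ (in unary) to a digit $d_n\in\{-1,0,1\}$, where $\xi=\sum_{n\ge1}d_n2^{-n}$.

\begin{theorem}\label{thm:prog}
There are a program $\Pi$ and a rational $\beta>0$ with the following property. From an efficient expansion of $\xi$ one can compute an integer $\ell\ge2$ and a rational $q$ such that $x^*=q+\beta\xi$ lies in $(0,1/\ell)$ and, for all $x$ sufficiently close to $x^*$, the pair $(x,1-\ell x)$ is subcritical if $x<x^*$ and supercritical if $x>x^*$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:irr}, \ref{thm:undec} and \ref{thm:det}]
Apply Theorem \ref{thm:sim} to the program of Theorem \ref{thm:prog}; this defines $k_0(r)$. Fix $k\ge k_0(r)$. From an efficient expansion of $\xi$ we compute $\ell$, $q$, $S$, $Q$ and $F=S\sqcup Q$. A $k$-graph that is $r$-Ramsey for $F$ is Ramsey for $(S,\dots,S,Q)$, and both properties are monotone. Hence both have threshold exponent
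\begin{equation}\label{eq:exponent}
\alpha^*=q'-\mu\beta\xi,\qquad\text{where }q'=\alpha_0-\mu q\in\mathbb Q.
\end{equation}
For $r=2$ we also obtain $m_{\inf}(S,Q)=1/\alpha^*$. It remains to choose $\xi$.

Every polynomial-time computable $\xi\in[-1,1]$ has an efficient expansion. Indeed, suppose that $y=2^n(\xi-\sum_{i<n}d_i2^{-i})$ lies in $[-2,2]$. Approximate $y$ to within $\frac12$, and let $d_n$ be a digit nearest to the approximation. Then $|y-d_n|\le1$, so we can continue. Given any polynomial-time computable $\xi_0$, take $\xi\in[-1,1]$ differing from $-\xi_0/(\mu\beta)$ by an integer. Then $\alpha^*-\xi_0\in\mathbb Q$, which proves Theorem \ref{thm:irr}.

Now take any Turing machine, run on empty input. Let $d_n=1$ if it halts at step $n$, and $d_n=0$ otherwise. Then $\alpha^*$ is rational, and it equals $q'$ if and only if the machine never halts. Alternatively, let $d_n$ be the $n$th binary digit of $\sqrt2-1$ if the machine halts within $n$ steps, and $0$ otherwise. Then $\alpha^*$ is rational if and only if the machine never halts. Both efficient expansions can be computed from the machine, so Theorem \ref{thm:undec} follows. The same choices give Theorem \ref{thm:det}.
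\end{proof}

\subsection{Proof strategy and sketch}
We describe Theorem \ref{thm:sim} for two colors. The $k$-graph $S$, forbidden in blue, is a sunflower with four edges and very small petals. Every such sunflower needs a red edge, and the choice of this edge affects only a bounded number of vertices.

The $k$-graph $Q$, forbidden in red, contains two \emph{pieces} $H^+$ and $H^-$ glued along their roots. We read a red $H^+$ rooted at $t$ as the assertion that $t$ is true, and a red $H^-$ as the assertion that $t$ is false. Avoiding $Q$ keeps these assertions consistent. For each rule we build a cluster of sunflowers that forces the coloring to deny a premise or to assert the conclusion. A third part of $Q$, a long cycle, accounts for the parameter $\theta$. Only its length depends on $\ell$, which is why $k$ can stay fixed.

Gadgets that force colors are familiar from the signal senders of Burr, Erd\H os and Lov\'asz \cite{BEL}. The difficulty here is that a random hypergraph contains \emph{every} sufficiently sparse gadget, including those we did not intend. We design the pieces so that any unintended cluster is either too dense to appear or leaves the coloring a harmless choice. The least solution of the Horn clauses then gives a good coloring.

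For Theorem \ref{thm:prog}, we use the classical simulation of machines by Horn clauses (see \cite{DEGV}), with one cell for each step. Every step adds $x$ to the potential and subtracts a toll chosen by the machine. The machine computes $x^*$ while it runs, and keeps the amount paid in $t$ steps within a constant of $tx^*$. If $x<x^*$, the potential becomes negative after boundedly many steps. If $x>x^*$, it grows until it pays for a contradiction.

\section{Setup and general lemmas}\label{sec:setup}
\subsection{Random hypergraphs}
Write $\delta(G)=\vv(G)-\alpha\e(G)$. Call $G$ \emph{$T$-sparse} if $\delta(J)\ge0$ for every $J\subseteq G$ with at most $T$ edges. Let $p=n^{-\alpha}$. By the first moment method, $\Gnp$ is a.a.s.\ $T$-sparse for every fixed $T$. By the second moment method, if $G$ is fixed and $m(G)<1/\alpha$, then any given set of $\Omega(n)$ vertices a.a.s.\ spans a copy of $G$ (as in \cite[Theorem 3.4]{JLR}). We also use two known $1$-statements.

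\begin{theorem}\label{thm:one}
Let $H,H'$ be $k$-graphs of maximum degree at least $2$, and let $r\ge2$. There is $C$ such that the following hold.
\begin{enumerate}
\item \textup{(\cite{CG,FRS})} If $p\ge Cn^{-1/m_k(H)}$, then $\Gnp$ is a.a.s.\ $r$-Ramsey for $H$.
\item \textup{(\cite[Theorem 5]{GNPSST})} Suppose that $m_k(H')\ge m_k(H)$, and that the maximum defining $m_k(H',H)$ is attained only by $H'$ itself. If $p\ge Cn^{-1/m_k(H',H)}$, then $\Gnp$ is a.a.s.\ Ramsey for $(H',H,\dots,H)$, with $r$ copies of $H$.
\end{enumerate}
\end{theorem}

\subsection{Slots and clauses}
Until the end of Section \ref{sec:sim}, fix $\Pi$ and $r$, and put $b=3r-2\ge4$. Constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\Pi$ and $r$, and not on $k$, $\ell$ or $x$. We take $k$ large in terms of $\Pi$ and $r$.

Let $\Pi'$ consist of $\Pi$ and the \emph{relay rule}, which has cost $0$, one premise, and the same tuple as its conclusion. The \emph{literals} of a rule or cell are $(t,-)$ for each premise $t$, and $(t,+)$ for the conclusion $t$. List the literals of each $R\in\Pi'$ as $(t_{R,i},\sigma_{R,i})$ for $i\in[b]$, with repetitions if necessary.

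Choose $L_0\ge a$ so that each $V(R)$ can be identified with a subset of $[L_0]$. Extend $[L_0]$ to $[L]$ by adding three new elements for every pair $(R,i)$, and let $\Gamma$ be the symmetric group on $[L]$. Choose $g_{R,i}\in\Gamma$ that maps $(1,\dots,a)$ to $t_{R,i}$, permutes the three elements belonging to $(R,i)$ cyclically, and fixes all other elements outside $[L_0]$.

A \emph{slot} is an element of $\Sigma=\Gamma\times\{+,-\}$. Put $N=|\Sigma|=2\cdot L!$, and note that $N\ge100b$. The group $\Gamma$ acts on $\Sigma$ by left multiplication. A \emph{clause} is a set of $b$ slots of the form
\[
C(R,g)=\{(gg_{R,i},\sigma_{R,i}):i\in[b]\},\qquad R\in\Pi',\ g\in\Gamma.
\]
For $i\ne i'$, the element $(gg_{R,i})^{-1}(gg_{R,i'})=g_{R,i}^{-1}g_{R,i'}$ determines $R$, $i$ and $i'$ through its action outside $[L_0]$. Therefore \emph{two distinct slots lie in $C(R,g)$ for at most one pair $(R,g)$}.

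Choose a positive integer $\omega$ such that all the numbers $w_R=\omega(|V(R)|-c(R))$ are integer multiples of $b-1$. Set
\[
w=\max_Rw_R,\qquad u_R=\frac{w-w_R}{b-1},\qquad h=\max_Ru_R,\qquad
\mu=\frac{\omega}{b(N+1)},\qquad \alpha_0=\Big\lfloor\frac{k}{b+7/2}\Big\rfloor.
\]
Let $\ell,x,\theta,\alpha$ be as in Theorem \ref{thm:sim}, so that $\alpha=k/(b+\frac72)+O(1)$.

\subsection{Frames and pieces}
The \emph{frame} $\Phi$ is a $k$-graph with one edge $f_s$ for each slot $s$. Its vertex set is divided into \emph{blocks}. Each block has a \emph{support} in $\Sigma$, and its vertices lie in $f_s$ exactly when $s$ is in the support. Number the $\Gamma$-orbits of two-element subsets of $\Sigma$ by $1,2,\dots$, and let $\nu(s,s')$ be the number of the orbit of $\{s,s'\}$. The blocks are as follows; their supports are pairwise distinct.
\[
\begin{array}{l|l|l}
\text{block}&\text{support}&\text{size}\\\hline
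U_v\quad(v\in[L])&\{(g,+):g(1)=v\}&\omega\\
W_C\quad(C=C(R,g))&C&h+1-u_R\\
X_{ss'}\quad(\{s,s'\}\in\binom{\Sigma}{2})&\{s,s'\}&\lambda+\nu(s,s')\\
W_s\quad(s\in\Sigma)&\Sigma\setminus\{s\}&\text{chosen below}\\
Y&\Sigma&\text{chosen below}\\
Y'&\Gamma\times\{+\}&\text{chosen below}\\
P_s\quad(s\in\Sigma)&\{s\}&\text{such that }|f_s|=k
\end{array}
\]
Let $X$ be the union of all the blocks $X_{ss'}$. The \emph{core} of a slot $s$ is
\[
K_s=X\cup W_s\cup\bigcup_{C\ni s}W_C.
\]
Choose $|W_s|$ so that $|K_s|=k-h$, where $\lambda$ is the largest integer for which this gives $|W_s|\ge h+2$ for all $s$. Then $|W_s|=O(1)$ and $\binom N2\lambda=k+O(1)$. Define
\[
\kappa=|X|+h+1,\qquad \rho=k-\kappa,\qquad D=k+(b-1)\rho-b\alpha_0.
\]
We have $|K_s|>\kappa$, $1\le\rho=O(1)$ and $D=7k/(2b+7)+O(1)$. In particular, $k/b\le D\le\frac7{15}k+O(1)$.

We choose $|Y|$ and $|Y'|$ so that
\begin{equation}\label{eq:tune}
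\vv(\Phi)+N(b-1)\rho+bh-b(N+1)\alpha_0=w.
\end{equation}
Since $\vv(\Phi)=Nk-\sum_B(|\operatorname{supp}B|-1)|B|$, summed over all blocks, this prescribes an integer value of the form $(N+1)D-2k+O(1)$ for $(N-1)|Y|+(N/2-1)|Y'|$. As $N-1$ and $N/2-1$ are coprime, there is a solution with $1\le|Y'|<N$, and it has
\begin{equation}\label{eq:Y}
|Y|=D-\frac{2(k-D)}{N-1}+O(1)>0.
\end{equation}
Finally, $|P_s|=k-|Y|-2k/N+O(1)\ge k/2$. So $\Phi$ is well defined, and all block sizes are $\Gamma$-invariant.

For a slot $s=(g,\sigma)$, let $H_s$ be obtained from $\Phi$ by adding one \emph{active} edge, consisting of $K_s$ and $h$ new vertices. The other edges are \emph{passive}. The \emph{sign} of $H_s$ is $\sigma$, and its \emph{root} is the tuple $(U_{g(1)},\dots,U_{g(a)})$. A \emph{piece} is a copy of some $H_s$. Note that the active edge has $h$ vertices of degree one, whereas each passive edge has at least $k/2$.

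\begin{lemma}\label{lem:aut}
For every automorphism of $\Phi$ there is $g\in\Gamma$ such that the automorphism maps $K_s$ to $K_{gs}$ and $U_v$ to $U_{g(v)}$, for all $s$ and $v$. Every $g\in\Gamma$ arises in this way. Consequently, the sign and root of a piece are well defined, and any two pieces of the same sign are isomorphic by a map preserving the root.
\end{lemma}
\begin{proof}
An automorphism permutes the edges, hence the slots, and it permutes the blocks according to their supports. It preserves the sizes $|X_{ss'}|$, so it maps each pair of slots into its own $\Gamma$-orbit. Considering pairs of equal sign, we see that it preserves signs. Say that it maps $(g_1,+)$ to $(\psi_+(g_1),+)$ and $(g_2,-)$ to $(\psi_-(g_2),-)$. Considering pairs of opposite sign gives $\psi_+(g_1)^{-1}\psi_-(g_2)=g_1^{-1}g_2$. Thus $\psi_+(g_1)g_1^{-1}=\psi_-(g_2)g_2^{-1}$ for all $g_1,g_2$, and this common value is the required $g$. The converse holds because the block sizes are $\Gamma$-invariant.

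An isomorphism $H_s\to H_{s'}$ preserves the active edge, so it restricts to an automorphism of $\Phi$ taking $K_s$ to $K_{s'}$. The cores are distinct, so $s'=gs$. Hence the isomorphism preserves sign and root. Finally, $\Gamma$ is transitive on the slots of each sign.
\end{proof}

We write $H^+$ and $H^-$ for the two types of piece. Let $S_q$ be the \emph{sunflower} with $q$ edges, consisting of a common \emph{kernel} of $\kappa$ vertices and $q$ disjoint \emph{petals} of $\rho$ vertices. The next lemma is what excludes unintended gadgets.

\begin{lemma}\label{lem:switch}
Suppose that $e_1,\dots,e_b$ form a copy of $S_b$, and that each $\Phi+e_i$ is a piece with active edge $e_i$. Then the sets $e_i\cap V(\Phi)$ are the cores of the $b$ slots of some clause $C(R,g)$. Moreover, $e_1\cup\dots\cup e_b$ has exactly $bh-(b-1)u_R$ vertices outside $V(\Phi)$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:aut}, $e_i\cap V(\Phi)=K_{s_i}$ for some slot $s_i$. These slots are distinct because $|K_s|>\kappa$. Of the $|X|+h+1$ vertices in $e_1\cap e_2$, at most $h$ lie outside $V(\Phi)$. Hence $K_{s_1}\cap K_{s_2}\ne X$, so $s_1$ and $s_2$ lie in a clause $C=C(R,g)$, and $K_{s_1}\cap K_{s_2}=X\cup W_C$. The nonempty block $W_C$ is therefore in the kernel, which forces $s_i\in C$ for every $i$. The kernel has $\kappa-|X|-|W_C|=u_R$ vertices outside $V(\Phi)$, and each petal has $h-u_R$.
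\end{proof}

\subsection{The forbidden hypergraphs}
The \emph{marker} $M$ has $\ell(N+1)$ cyclically ordered edges $e_1,e_2,\dots$, with each vertex in at most two of them. Consecutive edges share $D$ vertices, except that $|e_1\cap e_2|=D-\omega$. Nonconsecutive edges are disjoint, except that $|e_1\cap e_3|=\omega$. The \emph{root} of $M$ is $e_1\cap e_3$, the only intersection of size $\omega$. Each edge has $\Omega(k)$ vertices of degree one.

Let $S=S_4$. To form $Q$, take disjoint copies of $H^+$, $H^-$ and $M$. Identify the $i$th root block of $H^+$ with that of $H^-$ for every $i\in[a]$, and identify the root of $M$ with the first of these blocks. By \eqref{eq:Y},
\begin{equation}\label{eq:overlap}
\text{any two edges of $Q$ share at most $D+O(1)$ vertices.}
\end{equation}

For a $k$-graph $J$, define
\[
\varphi(J)=\vv(J)+\big((b-1)\rho-b\alpha\big)\e(J)=\vv(J)-(k-D-b\mu x)\e(J).
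\]
This is the value of $\delta$ after every edge of $J$ has been extended to a copy of $S_b$ using new petals.

\begin{lemma}\label{lem:rigid}
We have $\varphi(H^\pm)=O(1)$ and $\varphi(M)=\omega(1-\theta)$. Every nonempty proper subgraph $J$ of $H^\pm$ or of $M$ satisfies $\varphi(J)\ge\Omega(k)$.
\end{lemma}
\begin{proof}
As $\vv(M)=(k-D)\e(M)$, we have $\varphi(M)=b\mu x\ell(N+1)=\omega(1-\theta)$. A nonempty proper subgraph $J$ of $M$ has at most $\e(J)-1$ consecutive pairs of edges, so $\varphi(J)\ge D-\omega$.

Now let $J\subseteq H^\pm$ have $j$ passive edges. If $j=0$, then $\varphi(J)\ge D$, so let $j\ge1$. If $J$ omits the active edge, then by \eqref{eq:Y}, up to an error of $O(1)$,
\[
\varphi(J)=jD-(j-1)|Y|-\binom j2\lambda=D+\frac{j-1}{N-1}\Big(2(k-D)-\frac{jk}N\Big)\ge D.
\]
If $J$ contains the active edge, then, again up to $O(1)$,
\[
\varphi(J)=(j+1)D-(j-1)|Y|-\frac{2jk}N=\frac{2(N-j)(ND-k)}{N(N-1)}.
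\]
This vanishes for $j=N$. It is $\Omega(k)$ for $j<N$, since $ND\ge100k$.
\end{proof}

\subsection{Gadgets}
To \emph{thicken} an edge, designate $\rho$ of its degree-one vertices as a petal, and extend the edge to a copy of $S_b$ by adding $b-1$ new petals. The \emph{marker gadget} $\widehat M$ is obtained by thickening every edge of $M$.

For $R\in\Pi'$, the \emph{rule gadget} $G_R$ is obtained by thickening every edge of $\Phi$ and adding $b$ further edges, one for each $s\in C=C(R,\mathrm{id})$. The edge for $s$ consists of $K_s$, a set of $u_R$ new vertices common to all $b$ edges, and $h-u_R$ new vertices of its own. Any two of these cores meet in exactly $X\cup W_C$, so the $b$ edges form a copy of $S_b$. The \emph{ports} of $G_R$ are the blocks $U_v$ with $v\in V(R)$.

Thus each gadget is an edge-disjoint union of copies of $S_b$. Selecting one edge from each of these sunflowers gives a marker in $\widehat M$. In $G_R$ it gives a piece whose root and sign form a literal of $R$, when $U_v$ is identified with $v$. By \eqref{eq:tune} and Lemma \ref{lem:rigid},
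\begin{equation}\label{eq:gadget}
\delta(G_R)=w-(b-1)u_R+\omega x=\omega\big(|V(R)|-c(R)+x\big),\qquad\delta(\widehat M)=\omega(1-\theta).
\end{equation}

\begin{lemma}\label{lem:gadget}
Every nonempty proper subgraph $J$ of a gadget has $\delta(J)\ge\Omega(k)$.
\end{lemma}
\begin{proof}
Adding a missing edge from a sunflower that $J$ already uses lowers $\delta$ by at least $\alpha-\rho=\Omega(k)$. If $J$ uses all the sunflowers, the lemma therefore follows from \eqref{eq:gadget}. Otherwise we may assume that $J$ is a union of whole sunflowers. Let $J'$ consist of one edge from each. In all but at most one of these sunflowers the petals have degree one, so $\delta(J)\ge\varphi(J')-(b-1)\rho$. Now apply Lemma \ref{lem:rigid}.
\end{proof}

\section{Proof of Theorem \ref{thm:sim}}\label{sec:sim}
The construction of $S$ and $Q$ is effective, so it remains to verify (a) and (b). We call the $r$th color \emph{red}.

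\subsection{The subcritical case}
Let $(x,\theta)$ be subcritical with constant $T$, and let $T'$ be sufficiently large in terms of $T$ and $\ell$. To prove (a), it suffices to color any $T'$-sparse $k$-graph $G$ with no red $Q$ and no $S_4$ in any other color.

Call two edges \emph{close} if they share at least $\kappa$ vertices. The \emph{clusters} of $G$ are the components of this relation. A set of $q$ edges that is connected under closeness has $\delta\le k+(q-1)\rho-q\alpha$, which is negative for $q=b+4$. So every cluster has at most $b+3$ edges. A \emph{star} is a cluster that is a copy of $S_b$. We color as follows.
\begin{itemize}
\item A cluster with more than $b$ edges is colored entirely red.
\item In each star one edge, to be chosen below, is red. Each other color is used three times.
\item A cluster with fewer than $b$ edges uses each non-red color at most three times, and does not use red.
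\item A cluster with $b$ edges that is not a star has four edges that do not form an $S_4$. They receive color $1$, and each other non-red color is used three times.
\end{itemize}
Every copy of $S_4$ lies in one cluster, so no non-red color contains $S_4$. All red edges lie in the union $G_0$ of the stars and the clusters with more than $b$ edges.

\begin{claim}\label{clm:groups}
The edges of any piece or marker in $G_0$ lie in distinct stars. If two such subgraphs use a common star, then they use exactly the same stars. If both are pieces, then their active edges lie in the same star.
\end{claim}
\begin{proof}
Let $H\subseteq G_0$ be a piece or marker. Edges of one cluster share $k-O(1)$ vertices, so by \eqref{eq:overlap} the edges of $H$ lie in distinct clusters. Let $\overline H$ be the union of these clusters. We can build it from $H$ by adding edges one at a time, each close to an earlier one. Hence
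\[
0\le\delta(\overline H)\le\varphi(H)-(\alpha-\rho)\big(\e(\overline H)-b\,\e(H)\big).
\]
As $\varphi(H)=O(1)$, each of the clusters has exactly $b$ edges, and so is a star.

Let $H'$ be another piece or marker, and let $J$ consist of the edges of $H'$ in $\overline H$. Suppose that $J$ is nonempty and $J\ne H'$. Add to $\overline H$ the remaining edges of $H'$, and then the other edges of their stars. By Lemma \ref{lem:rigid}, the result has
\[
\delta\le\varphi(H)+\varphi(H')-\varphi(J)<0,
\]
a contradiction. By symmetry, this proves the second assertion.

If two pieces use the same stars, the numbers of degree-one vertices in corresponding edges differ by at most $(N+1)\rho=O(1)$. So an active edge cannot correspond to a passive one.
\end{proof}

A \emph{group} is the set of $N+1$ stars used by a piece in $G_0$, and its \emph{switch} is the star containing the active edge. Distinct groups are disjoint. No marker uses a star in a group, because $\e(M)\ne N+1$. Choose the red edge arbitrarily in each star that is not a switch. This determines all red markers, and distinct red markers use disjoint sets of stars. Call an $\omega$-set of vertices \emph{marked} if it is the root of a red marker.

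Consider a group, and let $\Phi'$ consist of its $N$ red edges chosen so far. Suppose that its switch has an edge $e$ such that $\Phi'+e$ is not a piece, or is a piece whose first root block is unmarked. Then we color $e$ red, and this group supplies no piece to a red copy of $Q$.

Call the remaining groups \emph{critical}. In a critical group we may identify $\Phi'$ with $\Phi$, and Lemma \ref{lem:switch} yields a clause $C(R,g)$. The rule $R$ and the injection $v\mapsto U_{g(v)}$ form a cell, whose points are $\omega$-sets of vertices of $G$. The literals of this cell are exactly the roots and signs of the $b$ pieces $\Phi'+e$. Also, by Lemma \ref{lem:switch}, the stars of the group span at most $\vv(G_R)$ vertices. Let $\cS$ be the system of all non-relay cells obtained in this way.

\begin{claim}
The system $\cS$ is not contradictory.
\end{claim}
\begin{proof}
Let $\cS'\subseteq\cS$ have at most $T$ cells. Take one critical group for each cell, and one red marker rooted at each point of $Z(\cS')$. Let $G'$ be the union of all their stars; no star is taken twice. The points in $V(\cS')$ cover at most $\omega|V(\cS')|$ vertices. We count the other vertices separately for each group and each marker. By \eqref{eq:gadget}, this gives
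\[
0\le\delta(G')\le\omega|V(\cS')|+\omega\sum_{\gamma\in\cS'}\big(x-c(\gamma)\big)-\omega\theta|Z(\cS')|=\omega\Delta(\cS').
\]
The claim follows from subcriticality.
\end{proof}

It follows that the cell of each critical group has a premise that is not derivable in $\cS$, or a conclusion that is derivable in $\cS$. (For relay cells this is trivial.) Color red an edge of the switch corresponding to such a literal. Now, among the red pieces with a marked first root block, every $H^+$ has a derivable root and every $H^-$ has a non-derivable root. So there is no red $Q$, which proves (a).

\subsection{The supercritical case}
Let $\cS_0$ be a system witnessing that $(x,\theta)$ is supercritical. Form $\cS$ by adding one relay cell for each tuple that occurs in $\cS_0$. By tidiness, adding such a cell to a subsystem raises its potential by at least $x$. So every nonempty subsystem of $\cS$ has positive potential.

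We build a $k$-graph $G^*$. Take disjoint $\omega$-sets, one for each point of $V(\cS)$. For each cell, attach a copy of its rule gadget by identifying the ports with the corresponding sets. For each point of $Z(\cS)$, attach a marker gadget rooted at the corresponding set. The gadgets are otherwise disjoint.

\begin{claim}
We have $m(G^*)<1/\alpha$.
\end{claim}
\begin{proof}
We show that $\delta(J)>0$ for every nonempty $J\subseteq G^*$. A gadget shares at most $\omega L=O(1)$ vertices with the others. By Lemma \ref{lem:gadget}, deleting from $J$ the edges of a partly used gadget therefore strictly lowers $\delta(J)$. Since $\delta(\emptyset)=0$, we may assume that $J$ is a union of whole gadgets. Let $\cS'$ be the set of their cells, and let $Z'$ be the set of points whose marker gadgets occur. By \eqref{eq:gadget},
\[
\frac{\delta(J)}\omega=|V(\cS')\cup Z'|-\theta|Z'|+\sum_{\gamma\in\cS'}\big(x-c(\gamma)\big)\ge\Delta(\cS')+(1-\theta)|Z'\setminus V(\cS')|>0.
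\]
Here we used $Z'\cap V(\cS')\subseteq Z(\cS')$, which holds by tidiness.
\end{proof}

\begin{claim}
The $k$-graph $G^*$ is Ramsey for $(S,\dots,S,Q)$.
\end{claim}
\begin{proof}
Suppose that some coloring shows otherwise. Since $b=3(r-1)+1$, every copy of $S_b$ has a red edge. So every marker gadget contains a red marker, and the gadget of every cell contains a red piece for one of its literals. We say that the cell \emph{asserts} this literal.

If $t$ is a tuple of a cell $\gamma\in\cS_0$, then the gadgets of $\gamma$ and of the relay cell of $t$ meet exactly in the blocks of $t$. These two cells cannot assert $t$ with opposite signs, since the two pieces and the marker at the first entry of $t$ would form a red $Q$.

We show by induction that the relay cell of every derivable $t$ asserts $(t,+)$. Let $\gamma\in\cS_0$ be a cell for which this is known for all premises. Then $\gamma$ asserts no negative literal, so it has a conclusion $t$ and asserts $(t,+)$. The relay cell of $t$ then cannot assert $(t,-)$, so it asserts $(t,+)$. This completes the induction. It also shows that every cell with derivable premises has a conclusion, whereas $\cS_0$ is contradictory.
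\end{proof}

\subsection{Passing to one forbidden hypergraph}
It remains to show that $\Gnp$ is a.a.s.\ $r$-Ramsey for $S\sqcup Q$ in the supercritical case. We adapt the argument for disjoint unions from \cite{GNPSST}.

\begin{claim}\label{clm:mk}
We have $1/m_k(Q)>(b-3)\alpha$.
\end{claim}
\begin{proof}
Let $J\subseteq Q$ have $j\ge2$ edges. If $j=2$, then $\vv(J)-k\ge k-D-O(1)=b\alpha-O(1)$ by \eqref{eq:overlap}. In general, Lemma \ref{lem:rigid} gives $\varphi(J)\ge-O(1)$, as the three parts of $Q$ overlap in $O(1)$ vertices. Since $k=(b+\frac72)\alpha+O(1)$, for $j\ge3$ we get
\[
\vv(J)-k-(b-3)\alpha(j-1)\ge\big(3\alpha-O(1)\big)j-\tfrac{13}2\alpha-O(1)>0.\qedhere
\]
\end{proof}

Split the vertex set of $\Gnp$ into $r+1$ nearly equal parts. We claim that a.a.s.\ each part is Ramsey for every $r$-tuple with entries in $\{S,Q\}$. Let $j$ be the number of entries equal to $S$.

If $j=r$, it suffices to find a copy of $S_{3r+1}=S_{b+3}$. There is one a.a.s., because $k>(b+3)\alpha$ implies $m(S_{b+3})<1/\alpha$. If $j=r-1$, we use a copy of $G^*$. If $j=0$, we use Theorem \ref{thm:one}(a) and Claim \ref{clm:mk}.

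Finally, let $1\le j\le r-2$, so that $b-3\ge3j+1$. Merging the $j$ colors assigned to $S$, we see that it suffices to be Ramsey for $(S_{b-3},Q,\dots,Q)$. We have $1/m_k(S_{b-3})=\rho<1/m_k(Q)$. The subgraph $S_i$ contributes $i/((i-1)\rho+1/m_k(Q))$ to the maximum defining $m_k(S_{b-3},Q)$. This ratio is strictly increasing in $i$, and it is less than $1/\alpha$ at $i=b-3$ by Claim \ref{clm:mk}. So Theorem \ref{thm:one}(b) applies, and the claim about the parts is proved.

Now suppose that an $r$-coloring has no monochromatic $S\sqcup Q$. For each color, at most one part contains both $S$ and $Q$ in that color. Hence there is a part in which every color avoids $S$ or avoids $Q$. This contradicts what we just proved, and completes the proof of Theorem \ref{thm:sim}.\qed

\section{Main technical lemma for Theorem \ref{thm:prog}}\label{sec:clock}
The notation of Sections \ref{sec:setup} and \ref{sec:sim} is no longer in force. A \emph{stack machine} has finitely many states and finitely many stacks over a finite alphabet. Each stack has a bottom symbol that is never popped, and is \emph{empty} if it contains nothing else. The \emph{label} of a configuration consists of the state and the top symbols of all stacks, and it determines which moves are available. A move sets a new state, and either pushes a symbol onto one stack, pops one stack, or leaves the stacks unchanged. Each move also carries an integer \emph{toll}. A tape can be stored in two stacks, so stack machines simulate multitape Turing machines with a constant slowdown.

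We need a machine that pays tolls at a prescribed rate with bounded error. The moves spent on computing the rate count as well.

\begin{lemma}\label{lem:clock}
There are a deterministic stack machine $\mathsf M$, positive integers $K,C$, and reals $\tau_0>\tau_1>\cdots$ with $0<\tau_j<2^{-j}$, such that the following hold.
\begin{enumerate}
\item All tolls have absolute value at most $C$. When started with $j$ ones on its first stack and the other stacks empty, $\mathsf M$ runs forever, and for every $t$ the total toll of its first $t$ moves is within $C$ of $t\tau_j/K$.
\item From an efficient expansion of $\xi$ one can compute an integer $J\ge100$ and a rational $q$ with $\tau_J=q+\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e(j)$ be the exponent of $2$ in $j+1$. Fix an interpreter that, given $j$ and $n$ in unary, simulates algorithm number $e(j)$ on input $n$ with polynomial overhead. For $n\ge j+4$, let $d_{j,n}$ be its output if it halts within $2^{\lfloor n/4\rfloor}$ steps with an output in $\{-1,0,1\}$. Otherwise let $d_{j,n}=0$. Define
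\[
\tau_j=2^{-j-1}+\sum_{n\ge j+4}d_{j,n}2^{-n}.
\]
Then $3\cdot2^{-j-3}\le\tau_j\le5\cdot2^{-j-3}$, so the sequence is strictly decreasing.

Given an efficient expansion $(d_n)$ with number $e$, we can compute $J\ge100$ with $e(J)=e$ that is so large that the time limit is met for all $n\ge J+4$. Then $\tau_J=\xi+2^{-J-1}-\sum_{n\le J+3}d_n2^{-n}$, which proves (b).

For (a), we first approximate arithmetic progressions in linear time. For multiples $u,s$ of $4^{-i}$ with $s\in[0,1]$, define a list $\Lambda_i(u,s)$ of $2^i$ integers as follows. Put $\Lambda_0(u,s)=(u)$. For $i\ge1$, let $\Lambda_i(u,s)$ be the concatenation of
\[
\Lambda_{i-1}([u],[s])\qquad\text{and}\qquad\Lambda_{i-1}([u+2^{i-1}s],[s]),
\]
where $[\cdot]$ rounds down to a multiple of $4^{-(i-1)}$. This rounding changes each of the $2^{i-1}$ terms in either half of the progression by at most $2^{i-1}4^{-(i-1)}=2^{1-i}$. Summing over the levels, entry number $n$ of $\Lambda_i(u,s)$, for $0\le n<2^i$, is within $2$ of $u+ns$. To find the entries modulo $32$, we only need $u$ modulo $32$. So a call at level $i$ handles numbers with $O(i+1)$ bits, and the running time satisfies $T(i)\le2T(i-1)+(i+1)^{O(1)}$. Hence $T(i)=O(2^i)$.

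For $i\ge j$, the digits $d_{j,n}$ with $n\le2i+1$ give a multiple $s_i\in[0,1]$ of $4^{-i}$ with $|s_i-\tau_j|\le4^{-i}$. This takes time $2^{i/2}(i+1)^{O(1)}$. Denote the entries of $\Lambda_i(2^is_i,s_i)$ by $A(n)$, for $2^i\le n<2^{i+1}$. Then
\begin{equation}\label{eq:A}
|A(n)-n\tau_j|\le2+2^{i+1}4^{-i}\le4.
\end{equation}
The residues of these entries modulo $32$ form \emph{batch $i$}. We can compute batch $i$ and place it on a stack, first entry on top, in $O(2^i)$ moves, with an absolute implied constant. By \eqref{eq:A} we have $|A(n)-A(n-1)|\le9$, so this difference is determined by the two residues.

The machine $\mathsf M$ has two output stacks. It first places batch $j$ on one of them, paying no toll. It then works in rounds of exactly $K$ moves. In each round, one move pops the residue of the next $A(n)$ and pays the toll $A(n)-A(n-1)$. The previous residue is kept in the state, and the first round pays $0$. The other $K-1$ moves have toll $0$. They advance the computation of the next batch on the other output stack, or do nothing if it is finished. If $K$ is a large enough constant, batch $i+1$ is ready when the $2^i$ rounds of batch $i$ end. The two stacks then exchange roles.

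The initial phase has $O(2^j)$ moves, and $2^j\tau_j<1$. After $n\ge1$ rounds the total toll is $A(2^j+n-1)-A(2^j)$, which is within $8$ of $(n-1)\tau_j$. This proves (a) with an absolute constant $C$.
\end{proof}

\section{Proof of Theorem \ref{thm:prog}}\label{sec:prog}
\subsection{The program}
Extend $\mathsf M$ to a machine $\mathsf M'$ that starts with empty stacks in a new state with two available moves. A \emph{probe} pushes a one onto the first stack and stays in the new state. The move \emph{go} enters the initial state of $\mathsf M$. Let $d$ be the number of stacks, and identify the labels with $\mathbb Z_h$ for some $h$.

Our tuples have the form
\[
(z,o,p_0,\dots,p_d,\mathbf c),
\]
where $\mathbf c$ is a list of $h$ entries. We call $o$ the \emph{name} of the tuple. The entries $p_i$ will point to names of earlier tuples. A label $\lambda$ will be recorded by the cyclic shift $\mathbf c^\lambda$ of $\mathbf c$ by $\lambda$ places.

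A variable of a rule is \emph{fresh} if it is in no premise, and its image in a cell is a \emph{fresh point} of that cell. For each rule we specify a \emph{gain}. The cost of the rule is the number of its fresh variables minus its gain.
\begin{itemize}
\item The \emph{seed} rule has no premise, one conclusion, and gain $\frac4{10}$.
\item The \emph{start} rule has premise $(z,o,p_0,p_1,\dots,p_d,\mathbf c)$ and conclusion $(z,o',o,p_1,\dots,p_d,\mathbf c^{\lambda_0})$, where $\lambda_0$ is the initial label. Its gain is $-\frac3{10}$.
\item The \emph{stop} rule has one premise, no conclusion, and gain $-\frac12$.
\item For each label $\lambda$ and each move available at $\lambda$, there is a \emph{move} rule with premises
\[
f^\circ=(z^\circ,p_0,p^\circ_0,\dots,p^\circ_d,\mathbf c)\qquad\text{and}\qquad f=(z,o,p_0,\dots,p_d,\mathbf c^\lambda).
\]
If the move pops stack $i$, there is instead one such rule for each label $\tilde\lambda$, with the third premise $\tilde f=(\tilde z,p_i,\tilde p_0,\dots,\tilde p_d,\mathbf c^{\tilde\lambda})$.

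The conclusion is obtained from $f$ by replacing $o$ with a fresh variable and $\lambda$ with the new label, and making the following further changes. A push onto stack $i$ replaces $p_i$ with $o$. A pop of stack $i$ replaces $p_i$ with $\tilde p_i$, and the new top symbol of this stack is read from $\tilde\lambda$. A probe also replaces $z$ with a fresh variable.

The gain is $0$ for a probe, $\frac1{10}$ for go, and $-y/(20C)$ for a move of $\mathsf M$ with toll $y$.
\end{itemize}
Since cells are injective, we also include every rule obtained from these by identifying non-fresh variables, provided that each tuple keeps distinct entries. Such a rule keeps its type and gain. This defines the finite program $\Pi$. Put $\beta=1/(20CK)$.

A \emph{history} is a sequence of cells $\gamma_0,\dots,\gamma_t$, with conclusions $f_0,\dots,f_t$, in which the fresh points of each cell occur in no earlier cell, and which has the following form. The cell $\gamma_0$ is a seed, and $\gamma_1$ (if present) is a start cell with premise $f_0$. Each later $\gamma_{s+1}$ is a move cell with $f^\circ=f_0$, $f=f_s$ and, for a pop, $\tilde f\in\{f_0,\dots,f_s\}$.

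\begin{claim}\label{clm:history}
The moves of a history form a run of $\mathsf M'$. For $s\ge1$, the tuple $f_s$ describes the configuration after $s-1$ moves, in the following sense.
\begin{enumerate}
\item Its entry $p_0$ is the name of $f_0$, and its final list is that of $f_0$ shifted by the label.
\item If stack $i$ is empty, its entry $p_i$ is the same as in $f_0$. Otherwise $p_i$ is the name of $f_{s'}$, where $\gamma_{s'+1}$ is the cell that pushed the current top symbol of stack $i$.
\end{enumerate}
Conversely, every finite run of $\mathsf M'$ comes from a history.
\end{claim}
\begin{proof}
We use induction on $s$, the case $s=1$ being the definition of the start rule. By (a), the label $\lambda$ in the rule of $\gamma_{s+1}$ is the true label, so its move is available. If the move is not a pop, then (a) and (b) clearly persist. If it pops stack $i$, then $\tilde f$ is the tuple $f_{s'}$ from (b), because names are distinct. In the configuration described by $f_{s'}$, stack $i$ is the current stack without its top symbol. So $\tilde\lambda$ supplies the correct top symbol and $\tilde p_i$ the correct pointer.

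For the converse, choose new points for all fresh variables, and follow the run. The entries prescribed by (a) and (b) are distinct, because each move pushes onto at most one stack. Any coincidences between different premises are allowed by one of the identified versions of the rule.
\end{proof}

Define the \emph{increment} of a cell to be its gain plus $x$, with $\theta$ subtracted if it is a seed or a probe. In a history every point is fresh in exactly one cell, and the first entries are exactly the points $z$ created by the seed and the probes. So a history is tidy, and its potential is the sum of its increments.

\subsection{The potential of a history}
Given an efficient expansion of $\xi$, take $J$ from Lemma \ref{lem:clock}(b), and put $x^*=\beta\tau_J$. Then $x^*-\beta\xi$ is a rational that we can compute, and $0<x^*<2^{-J}$. Choose an integer $\ell$ so that $x=x^*$ and $\theta=1-\ell x$ satisfy
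\begin{equation}\label{eq:range}
0<x<2^{-J},\qquad\frac1{10J+17}<\theta<\frac1{10J+13}.
\end{equation}
Such an $\ell$ exists because the interval for $\theta$ is longer than $2^{-J}$, and we can find one by approximating $x^*$. Clearly $\ell\ge2$ and $x^*<1/\ell$. From now on, let $x$ be close enough to $x^*$ that \eqref{eq:range} still holds.

A history consisting of a seed, a start cell and $j$ probes has potential
\[
P_j=\tfrac1{10}+(j+2)x-(j+1)\theta.
\]
By \eqref{eq:range} and $J\ge100$,
\begin{equation}\label{eq:P}
0<P_j<\tfrac1{10}\quad\text{for }0\le j\le J,\qquad P_{J+1}<(J+3)2^{-J}-\frac{3/10}{10J+17}<0.
\end{equation}
If the history continues with go and $t$ moves of $\mathsf M$, then by Lemma \ref{lem:clock}(a) its potential $\Delta$ satisfies
\begin{equation}\label{eq:walk}
\big|\Delta-\big(P_j+\tfrac1{10}+x+t(x-\beta\tau_j)\big)\big|\le\tfrac1{20}.
\end{equation}

\subsection{The case $x>x^*$}
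Take a history with $J$ probes, followed by go and enough moves of $\mathsf M$ to make the potential exceed $\frac12$. Append a stop cell whose premise is the last conclusion. The resulting system $\cS$ is tidy and contradictory. By \eqref{eq:P} and \eqref{eq:walk}, each nonempty initial segment has a positive sum of increments.

Every segment of consecutive cells has a sum of increments greater than $-1$. Indeed, the start cell contributes more than $-\frac3{10}$, the probes more than $-\frac1{10}$, any consecutive moves of $\mathsf M$ at least $-\frac1{10}$, and the stop cell more than $-\frac12$. The other increments are positive.

Let $\cS'\subseteq\cS$ be nonempty, and split it into maximal segments. Its potential is the sum of its increments, plus $1$ or $1-\theta$ for each point of $V(\cS')$ that is fresh in a cell outside $\cS'$. Each segment that does not contain the seed uses the name created by the cell just before it. These names are distinct, and each contributes $1$. Hence $\Delta(\cS')>0$, and $(x,\theta)$ is supercritical.

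\subsection{The case $x<x^*$}
Call a history \emph{viable} if all its initial segments have nonnegative potential. By \eqref{eq:P}, a viable history has $j\le J$ probes, so that $\beta\tau_j\ge x^*>x$. By \eqref{eq:walk}, viable histories therefore have at most $T_0$ cells, for some $T_0=T_0(x)$. Moreover, every viable history $\cH$ satisfies
\begin{equation}\label{eq:viable}
\Delta(\cH)<\tfrac4{10},\qquad\text{and}\qquad\Delta(\cH)+x<\tfrac3{10}\ \text{ unless $\cH$ is a single seed.}
\end{equation}

Put $T=2T_0+1$. Suppose that $\cS$ is a contradictory system in which all subsystems of at most $T$ cells have nonnegative potential. Then there is a list of distinct cells of $\cS$ that ends in a stop cell, and in which every premise is the conclusion of an earlier cell. The following claim shows that this is impossible.

\begin{claim}
Each cell of the list ends a viable history formed by it and earlier cells, and its fresh points occur in no earlier cell. In particular, it is not a stop cell.
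\end{claim}
\begin{proof}
Let $\gamma$ be a cell of the list, with gain $g$, and assume the claim for all earlier cells. Their conclusions then have distinct names. If $\gamma$ is a seed, put $\cH=\emptyset$. Otherwise let $f$ be its premise (for a move cell, the premise denoted by $f$), and let $\cH$ be the viable history with last conclusion $f$.

We first check that all premises of $\gamma$ are conclusions in $\cH$. Only move cells need an argument. The entry $p_0$ of $f$ is the name of $f^\circ$. The entry $p_0$ of an earlier seed is a fresh point different from all earlier names, so $f$ is not the conclusion of a seed. By Claim \ref{clm:history}(a) and the distinctness of names, $f^\circ$ is the first conclusion of $\cH$, and the rule of $\gamma$ uses the true label. If the move is a pop, the stack is therefore nonempty, and Claim \ref{clm:history}(b) shows that $\tilde f$ is a conclusion in $\cH$.

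It follows that
\[
0\le\Delta(\cH\cup\{\gamma\})\le\Delta(\cH)+g+x.
\]
By \eqref{eq:viable}, $\gamma$ is not a stop cell, and it can be a start cell only if $\cH$ is a single seed. Move cells have $g\le\frac1{10}$, so in all remaining cases $\Delta(\cH)+g+x<\frac12$.

Suppose that a fresh point of $\gamma$ occurs in an earlier cell, and let $\cH'$ be the viable history ending in that cell. Since names are distinct, each earlier cell determines its predecessor in a history. So $\cH\cap\cH'$ is a common initial segment, possibly empty, and has nonnegative potential. The fresh points of distinct earlier cells are disjoint, so $\Delta(\cH\cup\cH')$ is the sum of the increments of the cells in $\cH\cup\cH'$. It is therefore at most $\Delta(\cH)+\Delta(\cH')$. Adding $\gamma$ introduces fewer new points than it has fresh variables, and so
\[
\Delta(\cH\cup\cH'\cup\{\gamma\})\le\Delta(\cH)+\Delta(\cH')+g+x-1<\tfrac12+\tfrac4{10}-1<0.
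\]
This subsystem has at most $T$ cells, a contradiction.

Thus the fresh points of $\gamma$ are new. Appending $\gamma$ to $\cH$ gives a history, which is viable because its potential is nonnegative.
\end{proof}

So $(x,\theta)$ is subcritical, and the proof of Theorem \ref{thm:prog} is complete.\qed

\section{Concluding remarks}\label{sec:conc}
The reduction from the halting problem is effective. Applied to a machine that searches for a contradiction in ZFC, it gives a specific $k$-graph $F$ and a rational $q$ such that $\alpha_2(F)=q$ if and only if ZFC is consistent.

The most immediate open problem is to find the least uniformity in which irrational exponents, or undecidability, occur. Neither occurs for the symmetric problem in graphs, by \cite{RR95}. Our method separates quantities of order $k$ from constants depending on the program, so reaching small $k$ would need a different construction. The case $k=3$ is the subject of \cite[Problem 2.3]{C}.

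We also do not know whether $\alpha_r(F)$ exists for every hypergraph $F$. If it does, can it be approximated to any given precision by an algorithm? Theorem \ref{thm:undec} does not exclude this. Finally, we have located the thresholds of our examples only up to a factor $n^{o(1)}$, and it would be interesting to know whether some hypergraph has threshold $\Theta(n^{-\alpha})$ with $\alpha$ irrational.

\end{document}
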